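\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fg}{\mathfrak{g}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\diag}{diag}

\title[Exceptions to the $p$-adic Littlewood conjecture]{Generalized Hausdorff measure of the exceptions to the $p$-adic Littlewood conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E_p$ be the set of real numbers $\alpha$ with $\liminf_{q\to\infty}q|q|_p\|q\alpha\|_\Z>0$. The $p$-adic Littlewood conjecture predicts that $E_p$ is empty, and Einsiedler and Kleinbock proved that it has Hausdorff dimension zero. We show that there is an absolute constant $\theta<1$ such that $E_p$ is a countable union of sets which, for every small $\delta$, can be covered by $\exp(O(|\log\delta|^\theta))$ intervals of length $\delta$. In particular $\cH^h(E_p)=0$ for $h(\delta)=\exp(-|\log\delta|^s)$ and any $s>\theta$. Moreover, the continued fraction and the base $p$ expansion of any counterexample contain at most $\exp(O(n^\theta))$ blocks of length $n$. The main tool is an expansion estimate for the action of $\SL_2(\Z)$ modulo $p^L$ which applies to sets of size $p^{o(L)}$.
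\end{abstract}

\maketitle

\section{Introduction}

To say that a set has Hausdorff dimension zero is to say that it admits economical coverings, without saying how economical they are. A rate can be expressed through the generalized Hausdorff measure
\[
\cH^h(E)=\lim_{\delta\to0}\inf\Big\{\sum_i h(\diam U_i): E\subset\bigcup_iU_i,\ \diam U_i\le\delta\Big\}.
\]
Here $h$ is a \emph{dimension function}: it is nondecreasing, right continuous, and vanishes only at $0$ (see \cite{Rogers}). Dimension zero means that $\cH^h(E)=0$ for all the powers $h(\delta)=\delta^s$, and finer information comes from functions which tend to zero more slowly than every power. For the Liouville numbers, for instance, Olsen and Renfro \cite{OR} found all the functions $h$ that give measure zero.

Much less is known when dimension zero is proved by measure rigidity. An important example is the following. Let $p$ be a prime, let $|\cdot|_p$ be the $p$-adic absolute value and let $\|\cdot\|_\Z$ be the distance to the nearest integer. The \emph{$p$-adic Littlewood conjecture} of de Mathan and Teuli\'e \cite{dMT} asserts that the set
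\[
E_p=\Big\{\alpha\in\R:\ \liminf_{q\to\infty}q\,|q|_p\,\|q\alpha\|_\Z>0\Big\}
\]
is empty. Einsiedler and Kleinbock \cite{EK} proved that $E_p$ is a countable union of sets of box dimension zero. They used Lindenstrauss' measure classification \cite{Lin} and the strategy of Einsiedler, Katok and Lindenstrauss \cite{EKL} for the classical Littlewood conjecture. The proof passes to a limiting invariant measure, and it gives no rate.

In the opposite direction, Badziahin, Pavlenkov and Zorin \cite{BPZ} recently showed that if $E_p$ is not empty, then $\cH^h(E_p)>0$ for $h(\delta)=1/|\log\delta|$. They propose to approach the conjecture by improving this lower bound while strengthening \cite{EK} to finer dimension functions. As far as we know, $\cH^h(E_p)=0$ had not been proved for any explicit $h$ which tends to zero more slowly than every power.

In this paper we obtain such a strengthening of the Einsiedler--Kleinbock theorem, with a saving of a fixed power of $|\log\delta|$. Our main result reads as follows.

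\begin{theorem}\label{thm:main}
There is an absolute constant $\theta<1$ with the following property. If $p$ is a prime and $h$ is a dimension function such that
\[
\limsup_{\delta\to0}\frac{\log|\log h(\delta)|}{\log|\log\delta|}>\theta,
\]
then $\cH^h(E_p)=0$.
\end{theorem}

The quotient tends to $1$ for every power $h(\delta)=\delta^s$, and it equals $s$ for $h(\delta)=\exp(-|\log\delta|^s)$. Theorem \ref{thm:main} comes from a bound which holds at every scale. Let $\cN(X,\delta)$ be the least number of intervals of length $\delta$ needed to cover $X$, and put
\[
E_p(\varepsilon)=\{\alpha\in[0,1]:\ q\,|q|_p\,\|q\alpha\|_\Z\ge\varepsilon\ \text{ for all }q\ge1\}.
\]

\begin{theorem}\label{thm:covering}
With the same $\theta$, for every prime $p$ and every $\varepsilon>0$ there is $C>0$ such that
\[
\cN(E_p(\varepsilon),\delta)\le\exp\big(C|\log\delta|^\theta\big)\qquad\text{for all }0<\delta<1/2.
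\]
\end{theorem}

One can also ask how complicated a single counterexample may be. Badziahin, Bugeaud, Einsiedler and Kleinbock \cite[Theorem 2.1]{BBEK} proved that its continued fraction contains $e^{o(n)}$ blocks of length $n$. Further restrictions on this expansion and on the base $p$ expansion are given in \cite{Bad} and \cite{BKN}. We improve the subexponential bound to a stretched exponential one.

\begin{theorem}\label{thm:complexity}
With the same $\theta$, for every $\alpha\in E_p$ there is $C>0$ such that, for all $n\ge1$,
\begin{enumerate}
\item the continued fraction of $\alpha$ contains at most $\exp(Cn^\theta)$ distinct blocks of length $n$;
\item the base $p$ expansion of $\alpha$ contains at most $\exp(Cn^\theta)$ distinct blocks of length $n$.
\end{enumerate}
\end{theorem}

Consequently, a real number whose continued fraction violates the bound in (1) for every $C$ satisfies the $p$-adic Littlewood conjecture for all primes. The value of $\theta$ given by the proof is extremely close to $1$, so a wide gap remains between Theorem \ref{thm:main} and the lower bound of \cite{BPZ}. The constants $C$ are not explicit, because we use a qualitative theorem of \cite{BBEK} to start an induction on scales.

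The inductive step rests on an expansion estimate. For an integer matrix $g$, let $\|g\|$ be the largest absolute value of its entries. Let $\PP_L=\PP^1(\Z/p^L\Z)$ be the set of row vectors modulo $p^L$ which are nonzero modulo $p$, taken up to multiplication by units. The group $\SL_2(\Z)$ acts on $\PP_L$ on the right.

\begin{definition}
Let $w$ be a positive integer. A set $S\subset\SL_2(\Z)$ is \emph{$w$--admissible} if $\|g\|\le p^w$ for all $g\in S$, if $|S|\ge p^{\sqrt w}$, and if every left coset of an abelian subgroup contains at most $w^2$ elements of $S$.
\end{definition}

\begin{theorem}\label{thm:expansion}
There are absolute constants $c\in(0,1)$ and $J\in\Z_{>0}$ such that the following holds for every prime $p$ and all sufficiently large $w$. Let $S$ be a $w$--admissible set with $N=|S|\le p^{cw}$. Let $Y\subset\PP_{Jw}$ be a set whose image in $\PP_{jw}$ has at most $N^{13j}$ elements for $j=1,\dots,J$. Then
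\[
\sum_{g\in S}\sum_{x\in\PP_{Jw}}f(xg)f'(x)\le N^{1-c}\|f\|_2\|f'\|_2
\]
for all real functions $f,f'$ supported on $Y$.
\end{theorem}

The proof of Theorem \ref{thm:expansion} follows the scheme of Bourgain and Gamburd \cite{BG1,BG2}: a failure of expansion produces an approximate group, and this is ruled out by commutators and a sum--product argument. Their results modulo $p^L$ concern a fixed generating set and approximate groups whose size is a power of the modulus. Here $S$ varies and may have only $p^{\sqrt w}$ elements, so we cannot afford to lose any power of the modulus. The growth estimate which replaces theirs is Lemma \ref{lem:growth}.

To apply Theorem \ref{thm:expansion}, we let the blocks of partial quotients act on the ratios of consecutive denominators of convergents, viewed $p$-adically as in \cite{BBEK,Bad}. We show that, for elements of $E_p(\varepsilon)$, these ratios stay in a set $Y$ whose size is controlled by the number of blocks. Long blocks are then paths inside $Y$, and expansion shows that there are few of them.

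\section{Preliminaries}

Throughout, $p$ is a fixed prime and $v_p$ is the $p$-adic valuation.

\subsection{Continued fractions and the sets $S(w)$}\label{subsec:cf}

In this subsection and in Section \ref{sec:dim} we fix $\varepsilon>0$ with $E_p(\varepsilon)\ne\varnothing$, and implied constants may depend on $p$ and $\varepsilon$. The elements of $E_p(\varepsilon)$ are irrational. Since $pq\,|pq|_p=q\,|q|_p$, this set is mapped into itself by $\alpha\mapsto p\alpha \bmod 1$.

For a finite word $u=(a_1,\dots,a_n)$ of positive integers, put
\[
M(u)=\begin{pmatrix}0&1\\1&a_1\end{pmatrix}\cdots\begin{pmatrix}0&1\\1&a_n\end{pmatrix}=\begin{pmatrix}P_{n-1}&P_n\\Q_{n-1}&Q_n\end{pmatrix},
\]
so that $P_n/Q_n=[0;a_1,\dots,a_n]$. The empty word gives the identity. The matrix $M(u)$ determines $u$, and
\[
\|M(u)\|=Q_n,\qquad \|M(uu')\|\ge\|M(u)\|\,\|M(u')\|.
\]
The numbers of $[0,1]$ whose expansion begins with $u$ form an interval $I(u)$ of length between $Q_n^{-2}/2$ and $Q_n^{-2}$.

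For $\alpha=[0;a_1,a_2,\dots]$ we write $\alpha_n=[0;a_{n+1},a_{n+2},\dots]$. The M\"obius map of $M(a_1,\dots,a_n)$ sends $\alpha_n$ to $\alpha$, and
\begin{equation}\label{eq:errors}
Q_n\alpha-P_n=-\alpha_n(Q_{n-1}\alpha-P_{n-1}),\qquad |Q_{n-1}\alpha-P_{n-1}|\le 1/Q_n.
\end{equation}
Taking $q=Q_n$ in the definition of $E_p(\varepsilon)$, we see that the partial quotients of its elements are at most $K=\lfloor1/\varepsilon\rfloor$. Recall that if $x$ has partial quotients at most $K$, then
\begin{equation}\label{eq:bad}
|bx-a|\ge\frac1{(K+2)|b|}
\end{equation}
for all integers $a$ and $b\ne0$. If $x$ is rational, this holds as long as $|b|$ is smaller than the denominator of $x$.

Call a word \emph{allowed} if it has even length, possibly zero, and occurs as a block in the continued fraction of some element of $E_p(\varepsilon)$. For a positive integer $w$ define
\[
S(w)=\{M(u): u\text{ allowed},\ \|M(u)\|\le p^w\}\subset\SL_2(\Z),\qquad H(w)=\log_p|S(w)|.
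\]
Let $\cT=\{\alpha_n:\alpha\in E_p(\varepsilon),\ n\ge0\}$ be the set of tails. It contains $E_p(\varepsilon)$.

\begin{lemma}\label{lem:cut}
\begin{enumerate}
\item The set $\cT$ is covered by $|S(w)|$ intervals of length at most $(K+1)^4p^{-2w}$.
\item Let $\Lambda$ be a positive integer and let $w$ be large in terms of $\Lambda$ and $K$. Every allowed word with matrix in $S(\Lambda w)$ is a concatenation of $\Lambda+1$ allowed words with matrices in $S(w)$. In particular $H(\Lambda w)\le(\Lambda+1)H(w)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given an infinite word or a word of even length over $\{1,\dots,K\}$, let $u$ be its longest prefix of even length with $\|M(u)\|\le p^w$. Unless $u$ is the whole word, we have $\|M(u)\|>p^w/(K+1)^2$. Applied to the expansions of the points of $\cT$, this gives (1).

For (2), remove such a prefix $\Lambda+1$ times. If anything were left, the matrix of the word would have norm at least $(p^w/(K+1)^2)^{\Lambda+1}$, which exceeds $p^{\Lambda w}$ for large $w$.
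\end{proof}

The only consequence of measure rigidity that we need is the following.

\begin{theorem}[{\cite[Theorem 4.2]{BBEK}}]\label{thm:BBEK}
For every $\eta>0$, the set of pairs $(x,y)\in[0,1]\times\Z_p$ such that
\[
\max\{a,b\}\cdot|ax-b|\cdot|ay-b|_p\ge\eta\qquad\text{for all integers }a\ge1,\ b\ge0
\]
has box dimension zero.
\end{theorem}

The next lemma is the argument of \cite[Section 4]{BBEK}, applied to all the elements of $E_p(\varepsilon)$ at once.

\begin{lemma}\label{lem:zero}
We have $H(w)=o(w)$ as $w\to\infty$.
\end{lemma}

\begin{proof}
Let $\alpha\in E_p(\varepsilon)$, suppose that $p\nmid Q_{n-1}$, and put $y=-Q_n/Q_{n-1}\in\Z_p$. For $a\ge1$, $b\ge0$ and $q=aQ_n+bQ_{n-1}$, the relations \eqref{eq:errors} give
\[
\varepsilon\le q\,|q|_p\,\|q\alpha\|_\Z\le2\max\{a,b\}\cdot|ay-b|_p\cdot|a\alpha_n-b|.
\]
By Theorem \ref{thm:BBEK}, these tails $\alpha_n$ form a set $\cT'$ of box dimension zero. If $p\mid Q_{n-1}$, then $p\nmid Q_n$, so $\alpha_n=1/(a_{n+1}+\alpha_{n+1})$ with $\alpha_{n+1}\in\cT'$ and $a_{n+1}\le K$. Hence $\cT$ has box dimension zero.

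The words $u$ with $M(u)\in S(w)$ have length $O(w)$. For those of a given length, the intervals $I(u)$ have disjoint interiors, meet $\cT$, and have length at least $p^{-2w}/2$. Therefore $|S(w)|=O\big(w\,\cN(\cT,p^{-2w}/2)\big)=p^{o(w)}$.
\end{proof}

\begin{lemma}\label{lem:abelian}
Every left coset of an abelian subgroup of $\SL_2(\Z)$ contains $O(w)$ elements of $S(w)$.
\end{lemma}

\begin{proof}
We may assume that the subgroup is $\{\pm\gamma^n:n\in\Z\}$, where $\gamma$ has finite order, is hyperbolic, or is unipotent. In the first case it has at most six elements. Otherwise, let $g$ be an element of largest norm in the intersection of the coset with $S(w)$.

If $\gamma$ is hyperbolic and $\pm g\gamma^n\in S(w)$, then $2^{|n|}\le|\operatorname{tr}\gamma^n|\le4p^{2w}$, so $n=O(w)$.

If $\gamma$ is unipotent, it fixes a primitive column vector $y=(y_1,y_2)^T$. Put $z=gy=(z_1,z_2)^T$. The elements of the coset have the form $\pm\big(g+n\,z\,(y_2,-y_1)\big)$ with $n\in\Z$, and those in $S(w)$ satisfy $|n|\,\|y\|\,\|z\|\le2\|g\|$. It is therefore enough to show that
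\[
\|y\|\,\|z\|\ge\|g\|/(K+2).
\]
Let $(P,Q)^T$ be the second column of $g$, so that $Q=\|g\|$ and $|z_1Q-z_2P|=|y_1|$. The inequality is clear if $|z_2|\ge Q$. If $z_2=0$, then $|y_1|\ge Q$. If $0<|z_2|<Q$, it follows from \eqref{eq:bad} with $x=P/Q$.
\end{proof}

\subsection{Matrices modulo powers of $p$}

We record two elementary facts about the action on $\PP_L$.

\begin{lemma}\label{lem:commute}
Let $w\ge5$ and let $a,b\in\SL_2(\Z)$ have norms at most $2p^{2w}$. Then $ab=ba$ in each of the following cases:
\begin{enumerate}
\item $a$ and $b$ fix a common point of $\PP_{10w}$;
\item $a$ and $b$ commute modulo $p^{10w}$ with an integer matrix $\xi$ of trace zero such that $\xi\not\equiv0\pmod p$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\|ab-ba\|\le16p^{4w}$ and $|\det(ab-ba)|\le512p^{8w}<p^{10w}$.

In case (1), the matrix $ab-ba$ annihilates a primitive vector modulo $p^{10w}$, so its determinant is zero. Equivalently $\operatorname{tr}(aba^{-1}b^{-1})=2$, which means that $a$ and $b$ have a common eigenline in $\mathbb{C}^2$. We may assume that neither matrix is scalar. If the line is rational, both are unipotent up to sign and fix the same vector, so they commute. If not, its Galois conjugate is a second common eigenline, and again they commute.

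In case (2), attach to a matrix $g$ the vector $\omega(g)=(g_{11}-g_{22},g_{12},g_{21})$. Up to sign, the entries of $gg'-g'g$ are the coordinates of $\omega(g)\wedge\omega(g')$. The vector $\omega(\xi)=(2\xi_{11},\xi_{12},\xi_{21})$ is not divisible by $p^2$. Hence $\omega(a)$ and $\omega(b)$ are multiples of one vector modulo $p^{10w-1}$. Thus $p^{10w-1}$ divides $ab-ba$, which forces $ab=ba$.
\end{proof}

\begin{lemma}\label{lem:three}
If $g\in\SL_2(\Z)$ fixes three points of $\PP_{L+3n}$ whose images in $\PP_n$ are distinct, then $g$ is scalar modulo $p^L$.
\end{lemma}

\begin{proof}
Let $x_1,x_2,x_3$ be vectors representing the points. The binary quadratic form $x\mapsto\det(xg,x)$ vanishes at each of them modulo $p^{L+3n}$. Up to sign, its coefficients are $g_{12}$, $g_{11}-g_{22}$ and $g_{21}$. This is a linear system for the coefficients with determinant $\pm\prod_{i<j}\det(x_i,x_j)$, whose valuation is less than $3n$. So the coefficients vanish modulo $p^L$.
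\end{proof}

\subsection{Product sets}

For a subset $A$ of a group, $A^n$ is the set of products of $n$ elements of $A$. A finite set $A=A^{-1}$ containing the identity is a \emph{$D$--approximate group} if $A^2$ is covered by at most $D$ left translates of $A$. In this case $|A^n|\le D^{n-1}|A|$. All $\ell^2$ norms are taken with respect to counting measure.

We use the weighted Balog--Szemer\'edi--Gowers lemma, which goes back to \cite{BG1}, in the form given in \cite[Chapter 4]{Tao}.

\begin{theorem}\label{thm:BSG}
There is an absolute constant $C_0$ with the following property. Let $\nu$ be a symmetric probability measure on a finite group, let $D\ge2$, and suppose that $\|\nu*\nu\|_2>D^{-1}\|\nu\|_2$. Then there are a $D^{C_0}$--approximate group $A$ and a group element $x$ such that
\[
|A|\le D^{C_0}\|\nu\|_2^{-2}\qquad\text{and}\qquad\nu(xA)\ge D^{-C_0}.
\]
\end{theorem}

The kernel $\Gamma(3)$ of reduction modulo $3$ is a free subgroup of index $24$ in $\SL_2(\Z)$, so the following theorem of Safin applies to it.

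\begin{theorem}[\cite{Safin}]\label{thm:safin}
For every $n\ge1$ there is $c_n>0$ such that $|T^n|\ge c_n|T|^{\lfloor(n+1)/2\rfloor}$ for every finite subset $T$ of a free group which contains two noncommuting elements.
\end{theorem}

\section{Expansion modulo powers of $p$}

In this section we prove Theorem \ref{thm:expansion}, after three lemmas. Here $S$ is a $w$--admissible set and $N=|S|$. The phrase ``$w$ is large'' means that $w$ exceeds a bound depending only on $p$ and on the integer parameters of the statement. Since $N\ge p^{\sqrt w}$, any fixed positive power of $N$ eventually exceeds any fixed power of $w$.

For a function $f$ on $\PP_L$, put $(\pi(g)f)(x)=f(xg)$. This is a unitary representation of $\SL_2(\Z)$. For a finitely supported measure $\mu$ we write $\pi(\mu)=\sum_g\mu(g)\pi(g)$. We use the same notation for the diagonal action on $\PP_L\times\PP_L\times\PP_L$.

The first lemma turns a failure of expansion into an upper bound for product sets, with an exponent that is linear in $j$.

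\begin{lemma}\label{lem:structure}
For all positive integers $j,k$ there is $\eta=\eta(j,k)>0$ such that the following holds when $w$ is large. Let $S_1\subset S$ with $|S_1|\ge N^{1/2}$. Let $f,f'$ be nonnegative unit vectors in $\ell^2(\PP_{(j+30)w})$ such that $f$ is supported on at most $N^{13(j+30)}$ points and
\[
\langle\pi(g)f,f'\rangle\ge N^{-\eta}\qquad\text{for all }g\in S_1.
\]
Then there is $S_2\subset S_1$ with $|S_2|\ge N^{-1/10}|S_1|$ and
\[
\big|(S_2^{-1}S_2)^k\bmod p^{jw}\big|\le N^{40(j+30)}.
\]
\end{lemma}

\begin{proof}
Choose an integer $I$ so large that $\kappa=21(j+30)/I$ satisfies $C_0\kappa\le1/(10k)$, and put $\eta=2^{-I}/120$. Let $\mu$ be the uniform measure on $S_1$, so that $\|\pi(\mu)f\|_2\ge N^{-\eta}$.

We first remove the places where $f$ is concentrated. By a \emph{ball} we mean a fiber of the reduction map to $\PP_{10w}$. Given a ball $B$ and $g\in S$, the matrices $g^{-1}g'$ with $g'\in S$ which fix $B$ commute with each other, by Lemma \ref{lem:commute}(1). By admissibility there are at most $w^2$ such $g'$. If $\phi$ is supported on $B$, then $\pi(g)\phi$ and $\pi(g')\phi$ have disjoint supports for all other $g'$. Hence
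\[
\|\pi(\mu)\phi\|_2^2\le w^2N^{-1/2}\|\phi\|_2^2.
\]
Let $f_0$ be the restriction of $f$ to the balls $B$ with $\|f1_B\|_2^2>N^{-1/4}$, and let $f_1=f-f_0$. There are at most $N^{1/4}$ such balls, so the Cauchy--Schwarz inequality gives $\|\pi(\mu)f_0\|_2\le wN^{-1/8}$. Thus $\|\pi(\mu)f_1\|_2\ge N^{-2\eta}$.

Let $\sigma$ be the law of $g^{-1}g'$, where $g$ and $g'$ are independent with law $\mu$. Let $\sigma_n$ be its $n$-th convolution power, and let $\bar\sigma_n$ be the image of $\sigma_n$ in $\SL_2(\Z/p^{jw}\Z)$. We claim that
\begin{equation}\label{eq:l2}
\|\bar\sigma_n\|_2^{-2}\le N^{39(j+30)+1/4}\qquad\text{for }1\le n\le2^I.
\end{equation}
The operator $\pi(\sigma)=\pi(\mu)^*\pi(\mu)$ is positive semidefinite and $\|f_1\|_2\le1$. By the spectral theorem and Jensen's inequality,
\[
\langle\pi(\sigma_n)f_1,f_1\rangle\ge\langle\pi(\sigma)f_1,f_1\rangle^n\ge N^{-4\eta n}.
\]
Put $F=f_1\otimes f_1\otimes f_1$. The numbers $\langle\pi(g)f_1,f_1\rangle$ are nonnegative, so a second use of Jensen's inequality gives
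\[
\|\pi(\sigma_n)F\|_2\ge\sum_g\sigma_n(g)\langle\pi(g)f_1,f_1\rangle^3\ge N^{-12\eta n}\ge N^{-1/10}.
\]
Let $F_1$ be the restriction of $F$ to the triples whose points lie in three distinct balls. Then
\[
\|F-F_1\|_2^2\le3\sum_B\|f_11_B\|_2^4\le3N^{-1/4},
\]
and so $\|\pi(\sigma_n)F_1\|_2\ge N^{-1/10}/2$.

On the other hand, let $z$ be such a triple. Then $\|\pi(\sigma_n)1_{\{z\}}\|_2^2$ is the probability that $g^{-1}g'$ fixes $z$, for $g,g'$ independent with law $\sigma_n$. By Lemma \ref{lem:three} this forces $g^{-1}g'$ to be scalar modulo $p^{jw}$. There are at most four scalar matrices in $\SL_2(\Z/p^{jw}\Z)$, so the probability is at most $4\|\bar\sigma_n\|_2^2$. Therefore
\[
\|\pi(\sigma_n)F_1\|_2\le2\|\bar\sigma_n\|_2\|f_1\|_1^3\le2\|\bar\sigma_n\|_2\,N^{39(j+30)/2}.
\]
Comparing the two bounds proves \eqref{eq:l2}.

In particular the numbers $\|\bar\sigma_{2^i}\|_2$, for $0\le i\le I$, lie between $N^{-20(j+30)}$ and $1$. So for some $i<I$ the symmetric measure $\nu=\bar\sigma_{2^i}$ satisfies $\|\nu*\nu\|_2>N^{-\kappa}\|\nu\|_2$. Theorem \ref{thm:BSG} provides an $N^{1/(10k)}$--approximate group $A$ and an element $x$ such that
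\[
|A|\le N^{1/(10k)}\|\nu\|_2^{-2},\qquad\nu(xA)\ge N^{-1/10}.
\]
The measure $\nu$ is an average of left translates of the image of $\mu$. Hence, for some $x'$, the set $S_2$ of elements of $S_1$ whose reduction lies in $x'A$ has at least $N^{-1/10}|S_1|$ elements. The reduction of $(S_2^{-1}S_2)^k$ is contained in $A^{2k}$, and \eqref{eq:l2} gives
\[
|A^{2k}|\le N^{1/5}\|\nu\|_2^{-2}\le N^{40(j+30)}.\qedhere
\]
\end{proof}

The second lemma is a version modulo $p^R$ of the familiar argument with ratios of differences from sum--product theory; compare \cite{BGK,GKZ}.

\begin{lemma}\label{lem:ratio}
Let $Z$ be a set of at least two integers which are distinct modulo $p^s$, and suppose that $|Z|^4<p^R$. Then there are $z_1,\dots,z_4\in Z$ with $z_3\ne z_4$ such that $b=(z_1-z_2)/(z_3-z_4)$ lies in $\Z_p$ and the $|Z|^2$ numbers
\[
z+(b+1)z',\qquad z,z'\in Z,
\]
are distinct modulo $p^{s+R}$.
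\end{lemma}

\begin{proof}
Let $\mathcal R$ be the set of those ratios $(z_1-z_2)/(z_3-z_4)$ which lie in $\Z_p$. Its image in $\Z/p^R\Z$ is nonempty and proper, so it is not stable under adding $1$. Choose $b\in\mathcal R$ such that $b+1$ is outside this image.

Suppose that $z+(b+1)z'\equiv y+(b+1)y'\pmod{p^{s+R}}$ with $y,y',z,z'\in Z$. If $z'\ne y'$, then $v_p(z'-y')<s$. So $(y-z)/(z'-y')$ lies in $\Z_p$ and is congruent to $b+1$ modulo $p^R$, a contradiction. Thus $z'=y'$, and then $z=y$.
\end{proof}

The third lemma is a lower bound for product sets. As $t$ grows, the exponent of the modulus grows like $2^t$ while the exponent of $N$ grows like $4^t$.

\begin{lemma}\label{lem:growth}
For all positive integers $d,t$ there is an integer $k=k(d,t)$ such that the following holds when $w$ is large and $N^{t2^{t+2}}\le p^w$. Let $S'\subset S$ be contained in a coset of $\Gamma(3)$, with $|S'|\ge N^{1/2}$, and put $T=S'^{-1}S'$. Suppose that $T^d$ contains a matrix $g_*\ne1$ with $g_*\equiv1\pmod{p^{4000w}}$. Then
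\[
\big|T^k\bmod p^{24d2^tw}\big|\ge N^{4^t/7}.
\]
\end{lemma}

\begin{proof}
Put $r=1000w$ and $m=4r$. Let $\fg$ be the Lie ring of integer matrices of trace zero, with basis
\[
\mathsf h=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad\mathsf e=\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad\mathsf f=\begin{pmatrix}0&0\\1&0\end{pmatrix}.
\]
Determinants of triples of elements of $\fg$ are taken in this basis. Note that $T=T^{-1}$ and $1\in T$.

\medskip
\noindent\emph{Step 1: leading terms.}
Let $e\ge m$. We say that $g\in\SL_2(\Z)$ has \emph{leading term} $\zeta\in\fg$ at \emph{level} $e$ if
\[
g\equiv1+p^e\zeta\pmod{p^{e+m}}.
\]
Every $g=1+p^eX$ with $X$ integral has a leading term at level $e$, because $\det g=1$ gives $\operatorname{tr}X=-p^e\det X$. We say that $\zeta$ is \emph{available} at level $e$ if it is a leading term at that level of an element of $T^n$, where $n$ is bounded in terms of $d$ and $t$. Each element constructed below results from a number of applications of the following rules which is bounded in terms of $t$.
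\begin{itemize}
\item[(a)] If $\zeta,\zeta'$ are available at level $e$, then so are $\zeta\pm\zeta'$.
\item[(b)] If $\zeta,\zeta'$ are available at levels $e,e'$, then $[\zeta,\zeta']$ is available at level $e+e'$.
\item[(c)] If $p^v\zeta$ is available at level $e$, where $\zeta\in\fg$ and $0\le v\le2r$, then some $\zeta'\equiv\zeta\pmod{p^{2r}}$ is available at level $e+v$.
\end{itemize}
For (a), use the products $gg'^{\pm1}$. For (b), use the identity
\[
gg'g^{-1}g'^{-1}-1=(gg'-g'g)g^{-1}g'^{-1}.
\]
For (c), take a leading term of the same matrix at level $e+v$, and note that $m-v\ge2r$.

\medskip
\noindent\emph{Step 2: a linear form with many values.}
Let $\ell\ge m$ be the largest integer such that $g_*\equiv1\pmod{p^\ell}$. Since $p^\ell\le(2p^w)^{2d}+1$, we have $\ell\le3dw$. Let $\xi$ be a leading term of $g_*$ at level $\ell$. Then $\xi\not\equiv0\pmod p$, and all the conjugates $\Ad(s)\xi=s\xi s^{-1}$ with $s\in T^8$ are available at level $\ell$.

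Since $|S'|>w^2$, the set $T$ generates a nonabelian subgroup of the free group $\Gamma(3)$. This subgroup is Zariski dense in $\SL_2$, so its adjoint action is absolutely irreducible. By Burnside's theorem its image spans the nine-dimensional algebra $\operatorname{End}(\fg\otimes\Q)$. The spans of $\Ad(T^i)$ increase strictly until they stabilize, so $\Ad(T^8)$ already contains nine independent elements.

These are integer matrices with entries at most $p^{33w}$ in absolute value. Hence they generate a subgroup of $\operatorname{End}(\fg)$ of index at most $9!\,p^{297w}\le p^{300w}$. It follows that the $\Z_p$--module generated by $\Ad(T^8)\xi$ contains $p^{300w}(\fg\otimes\Z_p)$. By Nakayama's lemma three of its generators form a basis. We obtain $\xi_1,\xi_2,\xi_3$, available at level $\ell$, such that
\[
v_0:=v_p\big(8\det(\xi_1,\xi_2,\xi_3)\big)\le900w+3.
\]

Fix $g_1\in S'$ and consider the elements $\Ad(g_1^{-1}g)\xi$ for $g\in S'$. If $g$ and $g'$ give the same element modulo $p^{10w}$, then $g^{-1}g'$ commutes with $\xi$ modulo $p^{10w}$. By Lemma \ref{lem:commute}(2) and admissibility, this happens for at most $w^2$ matrices $g'$ when $g$ is given. So we get at least $N^{1/2}w^{-2}$ classes modulo $p^{10w}$.

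By Cramer's rule, the values modulo $p^r$ of the three forms $8\det(\xi_i,\xi_{i+1},\cdot)$, with indices modulo $3$, determine an element of $\fg$ modulo $p^{r-v_0}$, and $r-v_0\ge10w$. So one of the forms takes at least $(N^{1/2}w^{-2})^{1/3}\ge N^{1/7}$ values modulo $p^r$ on our elements. After a cyclic relabeling this form is
\[
\lambda(\zeta)=8\det(\xi_1,\xi_2,\zeta).
\]
We have found a set $W_0\subset\fg$ of elements available at level $e_0=\ell$, with $N^{1/7}\le|W_0|\le N$, on which $\lambda$ is injective modulo $p^r$.

\medskip
\noindent\emph{Step 3: multiplication.}
For all $\zeta,\zeta'\in\fg$ we have
\[
[\xi_1,[[\xi_2,\zeta],\zeta']]+[\xi_2,[[\zeta,\xi_1],\zeta']]+[\zeta,[[\xi_1,\xi_2],\zeta']]=8\det(\xi_1,\xi_2,\zeta)\,\zeta'.
\]
Indeed, both sides are alternating and trilinear in $(\xi_1,\xi_2,\zeta)$. For the triple $(\mathsf h,\mathsf e,\mathsf f)$, the left side is the image of $\zeta'$ under the Casimir operator
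\[
(\ad\mathsf h)^2+2\ad\mathsf e\ad\mathsf f+2\ad\mathsf f\ad\mathsf e,
\]
which is multiplication by $8$. Together with (a) and (b), this gives one more rule.
\begin{itemize}
\item[(d)] If $\zeta,\zeta'$ are available at levels $e,e'$, then $\lambda(\zeta)\zeta'$ is available at level $2\ell+e+e'$.
\end{itemize}

\medskip
\noindent\emph{Step 4: squaring the number of values.}
Put $R=\lfloor r/t\rfloor$. For $0\le i\le t$ we construct a set $W_i$ of $|W_0|^{2^i}$ elements, available at a common level $e_i$, on which $\lambda$ is injective modulo $p^{r+iR}$.

Suppose that $W_i$ is given and $i<t$. Since $|W_i|^4\le N^{2^{t+2}}\le p^{w/t}<p^R$, Lemma \ref{lem:ratio} applies to $Z=\lambda(W_i)$ with $s=r+iR$. It provides $z_n=\lambda(\zeta_n)$ with $\zeta_n\in W_i$, for $1\le n\le4$, and the ratio $b\in\Z_p$. Write $z_3-z_4=p^vu$ with $p\nmid u$, so that $v<2r$. By (a) and (d), for all $\zeta,\zeta'\in W_i$ the element
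\[
\lambda(\zeta_3-\zeta_4)\,\zeta+\lambda(\zeta_1-\zeta_2+\zeta_3-\zeta_4)\,\zeta'=p^v\,u\big(\zeta+(b+1)\zeta'\big)
\]
is available at level $2\ell+2e_i$. By (c), an element congruent to $u(\zeta+(b+1)\zeta')$ modulo $p^{2r}$ is available at level $e_{i+1}=2\ell+2e_i+v$.

Choose one such element for each pair $(\zeta,\zeta')$, and let $W_{i+1}$ be the resulting set. Since $r+(i+1)R\le2r$, Lemma \ref{lem:ratio} shows that different pairs give different values of $\lambda$ modulo $p^{r+(i+1)R}$. This completes the construction.

In particular, $W_t$ has at least $N^{2^t/7}$ elements, and they are distinct modulo $p^{2r}$. From $e_{i+1}\le2e_i+3\ell$ we get $e_t\le4\cdot2^t\ell$.

\medskip
\noindent\emph{Step 5: using many levels.}
Put $a=3\ell+v_0$, so that $2r\le a\le4\ell$. Apply (d) with $\zeta=\xi_3$, and then (c) with $v=v_0$. This raises the level of $\zeta'$ by $a$ and multiplies it by a fixed unit modulo $p^{2r}$. Starting from $W_t$ and repeating the operation, we find sets of matrices $V_i\subset T^n$ for $0\le i<2^t$, with $n$ bounded in terms of $d$ and $t$, such that
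\begin{itemize}
\item $|V_i|=|W_t|$;
\item the elements of $V_i$ are congruent to $1$ modulo $p^{e_t+ia}$;
\item the elements of $V_i$ are distinct modulo $p^{e_t+(i+1)a}$.
\end{itemize}
The products $\gamma_0\gamma_1\cdots\gamma_{2^t-1}$ with $\gamma_i\in V_i$ are distinct modulo $p^{e_t+2^ta}$. Indeed, the product modulo $p^{e_t+a}$ determines $\gamma_0$. After cancelling $\gamma_0$ we recover $\gamma_1$ in the same way, and so on. There are at least $N^{4^t/7}$ such products, and $e_t+2^ta\le8\cdot2^t\ell\le24d2^tw$. The lemma follows with $k=2^tn$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:expansion}]
We first fix the constants. Put $n=10^6$ and $d=2n$. Choose $t$ so large that $j=24d2^t$ satisfies
\begin{equation}\label{eq:t}
4^t/7>40(j+30).
\end{equation}
Let $J=j+30$, let $k=k(d,t)$ be given by Lemma \ref{lem:growth}, and put
\[
\eta=\min\{\eta(4000,n),\eta(j,k)\},\qquad c=\min\Big\{\frac\eta2,\ \frac1{t2^{t+2}},\ \frac1{20}\Big\}.
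\]
All these constants are absolute.

Suppose that the inequality of the theorem fails. We may assume that $f,f'$ are nonnegative unit vectors. Since $\langle\pi(g)f,f'\rangle\le1$, at least $N^{1-c}/2$ elements $g\in S$ satisfy
\begin{equation}\label{eq:corr}
\langle\pi(g)f,f'\rangle\ge N^{-c}/2\ge N^{-\eta}.
\end{equation}
Among them we can choose a set $S_1$ contained in one coset of $\Gamma(3)$, with $|S_1|\ge N^{1-c}/48\ge N^{9/10}$.

Define $\bar f$ on $\PP_{4030w}$ by letting $\bar f(x)$ be the $\ell^2$ norm of $f$ on the fiber over $x$, and define $\bar f'$ in the same way. These are unit vectors, and by the Cauchy--Schwarz inequality they also satisfy \eqref{eq:corr}. Apply Lemma \ref{lem:structure} to $S_1$ and $\bar f,\bar f'$ with parameters $(4000,n)$. Then apply it to the resulting subset and $f,f'$ with parameters $(j,k)$. We obtain $S'\subset S_1$ with $|S'|\ge N^{7/10}$ such that $T=S'^{-1}S'$ satisfies
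\begin{equation}\label{eq:upper}
\big|T^n\bmod p^{4000w}\big|\le N^{161200},\qquad\big|T^k\bmod p^{jw}\big|\le N^{40(j+30)}.
\end{equation}

By admissibility, $T\subset\Gamma(3)$ contains two noncommuting elements. So Theorem \ref{thm:safin} gives $|T^n|\ge c_nN^{n/4}>N^{161200}$. Two distinct elements of $T^n$ are therefore congruent modulo $p^{4000w}$, and their quotient is a matrix $g_*\in T^d$ as in Lemma \ref{lem:growth}. That lemma gives $|T^k\bmod p^{jw}|\ge N^{4^t/7}$, which contradicts \eqref{eq:t} and \eqref{eq:upper}.
\end{proof}

\section{Dimensionality of $E_p$}\label{sec:dim}

We return to the notation of Section \ref{subsec:cf}. Let $Y_L\subset\PP_L$ be the set of all points $[Q_{n-1}:Q_n]$, where $n\ge0$ and the $Q_n$ are the denominators of the convergents of some $\alpha\in E_p(\varepsilon)$. Blocks of partial quotients move these points inside $Y_L$, because
\begin{equation}\label{eq:move}
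(Q_{n-1},Q_n)\,M(a_{n+1},\dots,a_{n+i})=(Q_{n+i-1},Q_{n+i}).
\end{equation}

The point $[Q_{n-1}:Q_n]$ depends on all the first $n$ partial quotients. The next lemma shows that it can nevertheless be recovered, up to $O(L^2)$ possibilities, from two blocks of length $O(L)$, one in the expansion of $\alpha$ and one in that of $p^L\alpha$. The idea of counting integer matrices by forcing them into a quadratic field appears in the work of Bourgain and Lindenstrauss \cite{BL}.

\begin{lemma}\label{lem:residues}
We have $|Y_L|=O\big(L^2|S(5L)|^2\big)$.
\end{lemma}

\begin{proof}
We may assume that $L$ is large. Let $\alpha\in E_p(\varepsilon)$ and $n\ge0$. Put $b=\lfloor p^L\alpha\rfloor$ and $\beta=p^L\alpha-b\in E_p(\varepsilon)$. Let $Q'_i$ be the denominators of the convergents of $\beta$, and choose $n'$ with $Q'_{n'}\le Q_n<Q'_{n'+1}$. Let $M$ be the matrix of the first $n$ partial quotients of $\alpha$, and $M'$ that of the first $n'$ partial quotients of $\beta$. Consider the integer matrix
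\[
G=M'^{-1}\begin{pmatrix}p^L&-b\\0&1\end{pmatrix}M.
\]
It has determinant $\pm p^L$, and its M\"obius map sends $\alpha_n$ to $\beta_{n'}$. Modulo $p^L$, its rows generate the same module as $(0,1)M=(Q_{n-1},Q_n)$. So $G$ determines the point $[Q_{n-1}:Q_n]\in\PP_L$, and it is enough to count the matrices $G$.

By \eqref{eq:errors},
\[
\begin{pmatrix}1&-\alpha\\0&1\end{pmatrix}M=\diag(1/Q_n,Q_n)\,U,\qquad\begin{pmatrix}1&-\beta\\0&1\end{pmatrix}M'=\diag(1/Q'_{n'},Q'_{n'})\,U',
\]
where $U,U'$ have determinant $\pm1$ and entries of absolute value at most $1$. Hence
\[
G=U'^{-1}\diag\big(p^LQ'_{n'}/Q_n,\ Q_n/Q'_{n'}\big)\,U,
\]
and so $\|G\|=O(p^L)$.

By Lemma \ref{lem:cut}(1), the set $\cT$ is covered by $|S(5L)|$ intervals of length $O(p^{-10L})$. Fix two of these intervals, $I$ and $I'$. It remains to show that only $O(L^2)$ matrices $G$ arise with $\alpha_n\in I$ and $\beta_{n'}\in I'$.

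Fix one of them, say $G_0$, sending $\tau\in\cT\cap I$ to $\tau'\in I'$. For any other $G$, put $F=(\det G_0)G_0^{-1}G$. This is an integer matrix of determinant $\pm p^{2L}$ with $\|F\|=O(p^{2L})$. Attach to it the polynomial
\[
\Phi_F(X)=\det\big(F(X,1)^T,(X,1)^T\big)=-F_{21}X^2+(F_{11}-F_{22})X+F_{12}.
\]
Since $G$ sends a point of $I$ to a point of $I'$, we have $(1,-\tau')\,G\,(\tau,1)^T=O(p^{-9L})$. Also $G_0(\tau,1)^T=\rho\,(\tau',1)^T$ with $\rho=O(p^L)$. Therefore
\begin{equation}\label{eq:small}
\Phi_F(\tau)=\det\big(G(\tau,1)^T,G_0(\tau,1)^T\big)=O(p^{-8L}).
\end{equation}

Every nonzero $\Phi_F$ is an irreducible quadratic polynomial over $\Q$. Otherwise it would be a product of two integer polynomials of degree at most one, with coefficients $O(p^{2L})$. Then \eqref{eq:bad} would give $|\Phi_F(\tau)|\gg p^{-4L}$, contradicting \eqref{eq:small}. Moreover, the resultant of two nonzero polynomials $\Phi_F,\Phi_{F'}$ is
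\[
O\big(p^{6L}\max\{|\Phi_F(\tau)|,|\Phi_{F'}(\tau)|\}\big)=O(p^{-2L}).
\]
Being an integer, it vanishes. So all the nonzero $\Phi_F$ are proportional.

If all the $\Phi_F$ vanish, then $F=\pm p^L$ and we are done. Otherwise fix $F_1$ with $\Phi_{F_1}\ne0$. Its characteristic polynomial has the same discriminant as $\Phi_{F_1}$, so $\Q[F_1]$ is a quadratic field. Since $\Phi_F$ determines $F$ up to adding a scalar matrix, every $F$ belongs to this field. There it is an algebraic integer of norm $\pm p^{2L}$, and both of its conjugates have absolute value $\gg1$ and $O(p^{2L})$.

The ring of integers has at most $2L+1$ ideals of norm $p^{2L}$. Two of our elements which generate the same ideal differ by a unit whose conjugates are $O(p^{2L})$. There are $O(L)$ such units, uniformly in the field, because a real quadratic unit larger than $1$ is at least $(1+\sqrt5)/2$. This leaves $O(L^2)$ possibilities for $F$, and hence for $G$.
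\end{proof}

We can now carry out the induction on scales.

\begin{proposition}\label{prop:H}
There is an absolute constant $\theta<1$ such that $H(w)=O(w^\theta)$.
\end{proposition}

\begin{proof}
Let $c$ and $J$ be as in Theorem \ref{thm:expansion}. Choose an integer $\Lambda\ge2(13J+1)/c$, and then $\theta\in(1/2,1)$ with $(1-c/2)\Lambda\le\Lambda^\theta$. Both constants are absolute. We claim that, for all sufficiently large $w$,
\begin{equation}\label{eq:rec}
H(\Lambda w)\le\max\big\{\Lambda^\theta H(w),\ (\Lambda+1)\sqrt w\big\}.
\end{equation}
If $H(w)<\sqrt w$, this follows from Lemma \ref{lem:cut}(2). So assume that $H(w)\ge\sqrt w$, and put $S=S(w)$ and $N=|S|$. The set $S$ is $w$--admissible by Lemma \ref{lem:abelian}, and $N\le p^{cw}$ by Lemma \ref{lem:zero}. For $1\le j\le J$, the image of $Y=Y_{Jw}$ in $\PP_{jw}$ is $Y_{jw}$. Lemmas \ref{lem:residues} and \ref{lem:cut}(2) give
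\[
|Y_{jw}|=O\big(w^2N^{2(5j+1)}\big),
\]
which is at most $N^{13j}$ for large $w$. Thus Theorem \ref{thm:expansion} applies. It says that the matrix
\[
\mathcal A(x,y)=|\{g\in S:xg=y\}|,\qquad x,y\in Y,
\]
has operator norm at most $N^{1-c}$ on $\ell^2(Y)$.

Take an element of $S(\Lambda w)$ and an occurrence of its word in the expansion of some $\alpha\in E_p(\varepsilon)$. By Lemma \ref{lem:cut}(2) and \eqref{eq:move}, the element is a product $g_0g_1\cdots g_\Lambda$ with $g_i\in S$, and there is $x\in Y$ such that $xg_0\cdots g_i\in Y$ for every $i$. Counting all such tuples $(x,g_0,\dots,g_\Lambda)$, we get
\[
|S(\Lambda w)|\le\langle\mathcal A^{\Lambda+1}1_Y,1_Y\rangle\le N^{13J+(1-c)(\Lambda+1)}\le N^{(1-c/2)\Lambda}.
\]
This proves \eqref{eq:rec}.

Fix $w_0$ such that \eqref{eq:rec} holds for all $w\ge w_0$, and put $C=\max\{H(w_0),\Lambda+1\}$. By induction, $H(\Lambda^iw_0)\le C(\Lambda^iw_0)^\theta$ for all $i\ge0$. Since $H$ is nondecreasing, the proposition follows.
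\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:covering}]
We may assume that $E_p(\varepsilon)\ne\varnothing$. Given $\delta$, let $w$ be the least positive integer with $(K+1)^4p^{-2w}\le\delta$, so that $w=O(|\log\delta|)$. Since $E_p(\varepsilon)\subset\cT$, Lemma \ref{lem:cut}(1) gives $\cN(E_p(\varepsilon),\delta)\le p^{H(w)}$. Now apply Proposition \ref{prop:H}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Every $\alpha\in E_p$ is irrational, so $\inf_{q\ge1}q|q|_p\|q\alpha\|_\Z>0$. Hence $E_p$ is the union of the integer translates of the sets $E_p(1/n)$, $n\ge1$. It suffices to show that $\cH^h(E_p(\varepsilon))=0$ for every $\varepsilon>0$.

The assumption on $h$ provides $s>\theta$ and a sequence $\delta_i\to0$ such that $h(\delta_i)\le\exp(-|\log\delta_i|^s)$. By Theorem \ref{thm:covering},
\[
\cN(E_p(\varepsilon),\delta_i)\,h(\delta_i)\le\exp\big(C|\log\delta_i|^\theta-|\log\delta_i|^s\big)\longrightarrow0.\qedhere
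\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:complexity}]
After an integer translation we may assume that $\alpha\in E_p(\varepsilon)$ for some $\varepsilon>0$. Every block of $n$ partial quotients of $\alpha$ is a prefix of an allowed word of length at most $n+1$. The matrix of this word has norm at most $(K+1)^{n+1}$. So the number of blocks is at most $|S(w)|$ for some $w=O(n)$, and (1) follows from Proposition \ref{prop:H}.

Every block of $n$ digits of $\alpha$ in base $p$ is the initial block of a number $p^i\alpha\bmod1$, which belongs to $E_p(\varepsilon)$. Different blocks thus give different intervals $[ap^{-n},(a+1)p^{-n})$ meeting $E_p(\varepsilon)$. There are at most $3\,\cN(E_p(\varepsilon),p^{-n})$ of these, and (2) follows from Theorem \ref{thm:covering}.
\end{proof}

\end{document}
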